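\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\tab}{\hspace{.2in}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ket}[1]{|#1\rangle}

\title{Cut and Reset: Exact Preparation of Tensor Network States\\
with a Linear Number of Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tensor network states in two or more dimensions are easy to describe but
hard to prepare. The fastest general methods, adiabatic and dissipative,
only approach the target, and they use at least of order
$N\log(N/\varepsilon)$ gates for $N$ sites and error $\varepsilon$. We give
a protocol, cut and reset, that outputs the target state exactly. It uses
local gates and measurements, its expected number of gates is the optimal
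$O(N)$, and its expected depth is $O(\log N)$. It applies to nearly
isometric projected entangled pair states (PEPS) and high-temperature
commuting Gibbs states on all graphs of bounded degree, and to locally
gapped injective PEPS on lattices of any dimension. It also applies, with
no unproved hypothesis, to the spin-$3/2$ AKLT state on the honeycomb
lattice. Earlier measurement-based circuits for that state succeed with
exponentially small probability or produce a randomly altered state.
\end{abstract}

\section{Introduction}

Projected entangled pair states (PEPS) are a standard description of
entangled matter in two and more dimensions. Their tensors are not unitary,
however, so the description does not tell us how to make the state. Some
assumption is needed, since preparing arbitrary PEPS is as hard as
postselection~\cite{SWVC}.

The usual approach regards the PEPS as a ground state and approaches it by
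adiabatic evolution~\cite{GMC} or engineered dissipation~\cite{BSCT}. The
output is only approximate. Moreover, every site is worked on until its
share of the error is about $\varepsilon/N$, which puts the gate count at
least a logarithmic factor above the trivial lower bound $\Omega(N)$.
Shallow unitary circuits cannot in general remove the error, because a
geometrically local circuit creates no correlations beyond twice its depth.

Measurements offer a way to be exact. They produce the
Affleck--Kennedy--Lieb--Tasaki (AKLT) chain in constant depth~\cite{SCWG},
and broad classes of matrix product states in logarithmic
depth~\cite{MSBMR}. In higher dimensions the known schemes need special
tensors, through which a wrong outcome can be pushed to the
boundary~\cite{SV,ZGS}. Otherwise wrong outcomes are trapped in the cycles
of the lattice. Guo et al.~\cite{GLWKS} call this the loop problem. They
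leave it open for the AKLT state on the honeycomb lattice~\cite{AKLT},
a universal resource for measurement-based computation~\cite{WAR}.

We solve this problem with a linear number of gates and logarithmic depth,
for the honeycomb AKLT state and for large classes of PEPS with no symmetry
at all. When a measurement goes wrong, we undo the tensors on a shell
around it. This cuts the damaged region out of the state exactly, so the
region can be reset while everything outside it is kept.

Our circuits have a bounded number of qubits per site. They use arbitrary
two-qubit gates between nearby qubits, together with single-qubit
measurements. A classical controller sees the outcomes and chooses the
later gates, and depth counts layers of quantum operations. In this model
any unitary on a bounded connected region costs $O(1)$ gates
exactly~\cite{Bar}. The running time of our protocol is random, but its
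output is not.

Section~\ref{sec:ex} treats nearly isometric PEPS, where the method is
simplest. Section~\ref{sec:gen} gives the general protocol and its
analysis. Section~\ref{sec:app} applies it to Gibbs states, gapped PEPS and
the AKLT state, and Section~\ref{sec:conc} describes what remains open.

\section{Nearly Isometric PEPS}
\label{sec:ex}

Let $G$ be a graph with $N$ vertices and maximum degree $\Delta$. Place a
maximally entangled pair of bounded dimension on every edge, with one half
at each endpoint, and call the product of these pairs $\Phi$. A PEPS is
obtained by applying a linear map to the halves at each vertex. It is
\emph{injective} if all these maps are. By the polar decomposition, each
map is then a positive operator $Q_v$ followed by an isometry. The
isometries can be applied at the end in constant depth, so we ignore them.
For a set $S$ of vertices, define the unit vector
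\[
 \psi_S\ \propto\ \prod_{v\in S}Q_v\,\Phi .
\]
The target is the state in which $S$ contains every vertex. In this section
we assume that $1-\delta\le Q_v^2\le1$ for all $v$.

To \emph{try} an operator $A$ with $\|A\|\le1$ means to perform the
two-outcome measurement with Kraus operators $A$ (success) and
$K=(1-A^\dagger A)^{1/2}$ (failure). This takes one ancilla qubit. We
switch a vertex on by trying $Q_v$, and off by trying
$\sqrt{1-\delta}\,Q_v^{-1}$. Either trial fails with probability at most
$\delta$, whatever the input state.

\begin{center}
\begin{tabular}{|l|}
\hline
{\bf Cut and Reset for Nearly Isometric PEPS}\\[4pt]
{\bf Prepare} $\Phi$ and set $S\leftarrow\emptyset$, $F\leftarrow\emptyset$\\
{\bf Repeat}\\
\tab {\bf If} $F=\emptyset$\\
\tab\tab Choose $v\notin S$ and try $Q_v$\\
\tab\tab On success add $v$ to $S$; on failure add $v$ to $F$\\
\tab {\bf Else if} some $v\in S\setminus F$ has a neighbor in $F$\\
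\tab\tab Try $\sqrt{1-\delta}\,Q_v^{-1}$\\
\tab\tab On success remove $v$ from $S$; on failure add $v$ to $F$\\
\tab {\bf Else}\\
\tab\tab Replace the pair on every edge meeting $F$ by a fresh pair\\
\tab\tab Set $S\leftarrow S\setminus F$ and $F\leftarrow\emptyset$\\
{\bf Until} $S$ contains every vertex and $F=\emptyset$\\
\hline
\end{tabular}
\end{center}

A failed vertex cannot be reset at once. It is entangled with the rest of
the graph through the tensors of its neighbors, so discarding it would
leave a mixed state. The middle branch removes those tensors first.

\begin{thm}
\label{thm:ex}
If $\delta<1/(2\Delta+2)$, the procedure outputs the target PEPS exactly.
The expected number of trials is at most $N/(1-(2\Delta+2)\delta)$.
\end{thm}

\begin{proof}
We claim that, given all outcomes so far, the state is proportional to
$\prod_{v\in F}K_v\,\psi_S$, where $K_v$ is the failure operator that
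occurred at $v$. Trials preserve this form, because operators at different
vertices commute. In the last branch, no neighbor of $F$ outside $F$
carries an operator. The pairs on edges meeting $F$ are then acted on only
by the operators at $F$, and those operators act on nothing else. These
pairs therefore form a tensor factor of the state, and replacing them gives
$\psi_{S\setminus F}$. This proves the claim, and with it the exactness of
the output.

Suppose that $T$ trials have been made, of which $f$ failed. Each failure
accounts for at most $\Delta$ vertices switched off and at most one vertex
dropped from $S$ at a reset. Hence at most $N+(\Delta+1)f$ trials switched
a vertex on, and
\[
 T\le N+(\Delta+1)f+\Delta f+f=N+(2\Delta+2)f .
\]
If the run is stopped after at most $t$ trials, then
$\mathbb Ef\le\delta\,\mathbb ET$. Solve for $\mathbb ET$ and let
$t\to\infty$.
\end{proof}

Theorem~\ref{thm:weak} below shows that a parallel version has depth
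$O(\log N)$ when $\delta\le1/(50(\Delta+1))$.

\subsection{Earlier approaches}

Schwarz, Temme and Verstraete~\cite{STV} grow an injective PEPS one tensor
at a time, using global measurements and rewinding, in time polynomial in
$N$ and the inverse gap. Ge, Moln\'ar and Cirac~\cite{GMC} reduce the cost
on lattices to $N\,\mathrm{polylog}(N/\varepsilon)$ gates when the gap is
uniform. For nearly isometric PEPS the best bound is that of Baruah,
Styliaris, Cirac and Trivedi~\cite{BSCT}. They use $O(\log(N/\varepsilon))$
layers of local channels, and so $O(N\log(N/\varepsilon))$ gates, for
$\delta$ below a threshold of order $1/\Delta$. Our threshold has the same
order, and we remove both the error and the logarithmic factor in the gate
count. In one dimension, Murota et al.~\cite{MSBMR} obtain exactness from
postselected maps close to the identity, and they also use the inverses of
these maps.

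Two techniques that we use come from classical perfect sampling. Fill and
Huber~\cite{FH} keep a partial sample exactly distributed given the whole
history, and after a rejection they discard only a neighborhood of it.
Feng, Guo and Yin~\cite{FGY} make rejections rare by acting on a ball
across which correlations have decayed. A classical sampler can isolate a
region by reading its boundary. Reading would damage a quantum state, which
is why we need the cut.

\section{Cut and Reset}
\label{sec:gen}

Most tensors of interest are far from isometric, and those of the AKLT
state are not even injective. We now allow a tensor to be switched on and
off by operators that act on a larger region.

Let $V$ be a finite set of \emph{sites}. Each site $v$ has a Hilbert space
$\cH_v$ of bounded dimension with a distinguished unit vector $\ket0$.
Write $\cH_U$ for the space of a set $U$ of sites. Let $E$ be a family of
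$N$ \emph{terms}, which are sets of sites of bounded size covering $V$.
Gates may act on sites that share a term. Two terms are adjacent if they
intersect, and $d$ is the resulting graph distance between terms. Put
\[
 D_r(e)=\{f\in E:d(e,f)\le r\},\qquad
 B_r(e)=\bigcup_{f\in D_r(e)}f,\qquad M_r=\max_e|D_r(e)| .
\]
For a set $C$ of terms, $D_r(C)$ and $B_r(C)$ are the unions over $e\in C$.
Note that $B_r(e)$ and $B_r(f)$ are disjoint when $d(e,f)>2r+1$.

We are given a unit vector $\psi_S$ for each $S\subseteq E$, with
$\psi_\emptyset=\ket0_V$, and the target is $\psi_E$. We require that the
family \emph{splits}: if each term of $S$ is contained in $U$ or disjoint
from $U$, and $S'$ consists of those disjoint from $U$, then
\begin{equation}
\label{eq:split}
 \psi_S=\varphi\otimes\varphi',\qquad \psi_{S'}=\ket0_U\otimes\varphi'
\end{equation}
for some $\varphi\in\cH_U$ and $\varphi'\in\cH_{V\setminus U}$.

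The family has \emph{switches of range $\rho$ and loss $\delta$} if, for
every $S$ and $e\notin S$, there are operators $A^{\rm on}$ and
$A^{\rm off}$ of norm at most one with the following properties. We write
$S+e$ for $S\cup\{e\}$.
\begin{itemize}
\item[(a)] $A^{\rm on}\psi_S=c\,\psi_{S+e}$ and
 $A^{\rm off}\psi_{S+e}=c'\psi_S$, where $|cc'|^2\ge1-\delta$.
\item[(b)] Both operators act on $B_\rho(e)$ and depend on $S$ only through
 $S\cap D_\rho(e)$.
\item[(c)] If $d(e,f)>\rho$, all switches of $e$ and their adjoints commute
 with all switches of $f$.
\end{itemize}

Let $M=M_{2\rho+1}$. Color the terms greedily with $M$ colors, so that
distinct terms of one color are more than $2\rho+1$ apart. The protocol
keeps the set $S$ of terms that are on and the set $F$ of unrepaired
failures. A \emph{cluster} is a connected component of $F$, where two terms
are joined if they are within distance $2\rho+1$. One pass through the
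Repeat loop is a \emph{round}.

\begin{center}
\begin{tabular}{|l|}
\hline
{\bf Cut and Reset (General Form)}\\[4pt]
{\bf Prepare} $\ket0_V$ and set $S\leftarrow\emptyset$, $F\leftarrow\emptyset$\\
{\bf Repeat}\\
\tab {\bf For} each color in turn, and all terms $e$ of that color in parallel\\
\tab\tab {\bf If} $e\notin S$ and $d(e,F)>\rho+1$, try $A^{\rm on}$; on success add $e$ to $S$\\
\tab\tab {\bf If} $e\in S$ and $d(e,F)=\rho+1$, try $A^{\rm off}$; on success remove $e$ from $S$\\
\tab\tab {\bf If} the trial failed, add $e$ to $F$\\
\tab {\bf For} all clusters $C$ with no term of $S$ at distance exactly $\rho+1$, in parallel\\
\tab\tab Reset every site of $B_\rho(C)$ to $\ket0$\\
\tab\tab Set $S\leftarrow S\setminus D_\rho(C)$ and $F\leftarrow F\setminus C$\\
{\bf Until} $S=E$ and $F=\emptyset$\\
\hline
\end{tabular}
\end{center}

Trials of one color act on disjoint sets of sites. The outcome of one
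affects neither whether another is made nor which operator it uses. We may
therefore analyze them as if they were made one after another.

\begin{lem}
\label{lem:inv}
At all times, given all earlier outcomes, the state is proportional to
$K\psi_S$. Here $K=\prod_{f\in F}K_f$, and $K_f$ is the failure operator
that occurred at $f$. Each trial fails with conditional probability at
most $\delta$.
\end{lem}

\begin{proof}
A trial at $e$ is made only when $d(e,F)>\rho$. By (c), the switches and
failure operators of $e$ then commute with every $K_f$. So by (a), either
outcome preserves the stated form. Since $\|A^{\rm off}\|\le1$,
\[
 \|A^{\rm on}K\psi_S\|\ \ge\ \|A^{\rm off}A^{\rm on}K\psi_S\|
 \ =\ \|KA^{\rm off}A^{\rm on}\psi_S\|\ =\ |cc'|\,\|K\psi_S\| .
\]
An on-trial thus succeeds with probability at least $1-\delta$. Exchanging
the two switches gives the same bound for an off-trial.

Now let a cluster $C$ be reset, and put $U=B_\rho(C)$. A term that meets
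$U$ is within distance $\rho+1$ of $C$. If it belongs to $S$, it is
therefore in $D_\rho(C)$, and so contained in $U$. Hence \eqref{eq:split}
holds with $S'=S\setminus D_\rho(C)$. By (b), $K_f$ acts inside $U$ for
$f\in C$ and outside $U$ for $f\in F\setminus C$. The state is a product
across $U$, and the reset turns it into
$\prod_{f\in F\setminus C}K_f\,\psi_{S'}$.
\end{proof}

\begin{thm}
\label{thm:main}
Suppose that the family splits and has switches of range $\rho$ and loss
$\delta$, with $50\,\delta M\le1$. Then the protocol halts with probability
one and outputs $\psi_E$ exactly. The number $T$ of trials and the number
$W$ of rounds satisfy
\[
 \Pr(T\ge t)\le2^{-t/(4M)},\qquad \Pr(W>2k+2)\le N2^{-k}
\]
for all integers $t\ge2N$ and $k\ge0$. In particular, if $\rho$ and $M$ are
bounded, the expected number of gates is $O(N)$ and the expected depth is
$O(\log N)$.
\end{thm}

\begin{proof}
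Exactness follows from Lemma~\ref{lem:inv}. For the running time we count
witness trees, in the manner of Moser and Tardos~\cite{MT}.

\emph{Labels.} The first trial at $e$ is an on-trial. When an on-trial at
$e$ is made, $F$ has no term in $D_{\rho+1}(e)$. If it succeeds, $e$ stays
on and is not tried again until a failure occurs in $D_{\rho+1}(e)$. If it
fails, it is itself such a failure. Also, two off-trials at $e$ always have
an on-trial at $e$ between them.

For each trial at $e$ other than the first, define its \emph{parent} to be
the latest earlier failed trial in $D_{\rho+1}(e)$. By the facts just
listed, the parent exists, and two trials at $e$ in the same direction (on
or off) have different parents. Label the first trial at $e$ by $e$. Label
any later trial by $e$, its direction, and the label of its parent. Labels
are distinct, and each is known before its trial is made. By
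Lemma~\ref{lem:inv}, for any fixed set of $k$ labels,
\begin{equation}
\label{eq:labels}
 \Pr(\text{all $k$ labels occur as failed trials})\le\delta^k .
\end{equation}

\emph{Trials.} A failure is the parent of at most $2M$ trials, and at most
$N$ trials have no parent. So if $T\ge t\ge2N$, at least
$k=\lceil t/(4M)\rceil$ of the first $t$ trials fail. This has probability
at most $\binom tk\delta^k\le(4\mathrm eM\delta)^k\le2^{-k}$. In particular
$T$ is almost surely finite.

\emph{Groups of failures.} Consider all failed trials of the whole run, and
join two if their terms are within distance $2\rho+1$. Call the components
\emph{groups}. A group contains the parents of its members. The parent
edges form a forest, so the group has a spanning tree containing all of
them.

If the group has $k$ members, its labels are determined by the following
data: the shape of this tree as a rooted plane tree (at most $4^k$
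choices), the term of the root ($N$ choices), and the direction of each
member ($2^k$ choices). For each edge we also give the term at its far end
(at most $M$ choices), and whether it leads to a parent, a child or neither
(three choices). By \eqref{eq:labels}, some group has exactly $k$ members
with probability at most $N(24M\delta)^k\le N2^{-k}$. Summing over sizes,
some group has more than $k$ members with probability at most $N2^{-k}$.

\emph{Rounds.} Let $Y$ be the set of terms of a group. Every failure within
distance $2\rho+1$ of $Y$ belongs to the group. We claim that if the group
has no failure in rounds $r$ and $r+1$, then it has none later.

In round $r$, let $C\subseteq Y$ be a cluster and let $d(e,C)=\rho+1$. Then
$d(e,F)=\rho+1$ throughout the trials of that round, since a term of $F$
closer to $e$ would belong to $C$. If $e$ is on, it is therefore tried, and
the trial succeeds. So every cluster in $Y$ is reset at the end of round
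$r$. In round $r+1$, every term of $Y$ that is off is switched on. After
that, no term of $Y$ is tried unless a new failure has first occurred
within distance $\rho+1$ of it, that is, in $Y$. There can be no first such
failure, and the claim follows.

If all groups have at most $k$ members, there is thus no failure after
round $2k$. Round $2k+1$ then resets all clusters, and round $2k+2$
switches on all remaining terms.

Finally, a trial costs $O(1)$ gates, resets cost $O(1)$ gates per failure,
and a round has depth $O(1)$.
\end{proof}

It remains to construct switches. Applying a tensor directly may change the
norms of different vectors by very different factors. The next lemma shows
that only a local subspace containing the state matters.

\begin{lem}
\label{lem:sub}
Fix $R$. Suppose that for each $S$ and $e\notin S$ there are a subspace
$\cG\subseteq\cH_{B_R(e)}$ and a linear map $L:\cG\to\cH_{B_R(e)}$, both
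determined by $e$ and $S\cap D_R(e)$, such that
\[
 \psi_S\in\cG\otimes\cH_{V\setminus B_R(e)},\qquad L\psi_S\propto\psi_{S+e}.
\]
Let $a_-$ and $a_+$ be the least and greatest values of $\|L\xi\|^2$ over
unit vectors $\xi\in\cG$. If always $a_-\ge(1-\delta)a_+>0$, then the
family has switches of range $2R+1$ and loss $\delta$.
\end{lem}

\begin{proof}
Let $P$ and $P'$ be the orthogonal projectors onto $\cG$ and $L\cG$. Put
$A^{\rm on}=a_+^{-1/2}LP$ and $A^{\rm off}=a_-^{1/2}L^{-1}P'$. Both have
norm one, and (a) holds with $|cc'|^2=a_-/a_+$. They act on $B_R(e)$, which
gives (b) and (c).
\end{proof}

To apply Theorem~\ref{thm:main} we then need a single $R$ for which
$50\,\delta M_{4R+3}\le1$.

\section{Applications}
\label{sec:app}

The first two applications concern \emph{filtered states}
\[
 \psi_S\propto Q_S\ket0_V,\qquad Q_S=\prod_{e\in S}Q_e ,
\]
where $Q_e$ acts on the term $e$, the $Q_e$ commute, and
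$\kappa^{-1}\le Q_e\le1$ for a constant $\kappa$. Such families clearly
split. This is the class studied in~\cite{GMC}. It contains every injective
PEPS: take the entangled pairs as sites, and for each vertex take the pairs
at that vertex as a term.

\paragraph{Commuting Gibbs states}
Let $H=\sum_eh_e$, where the $h_e$ commute and $0\le h_e\le1$. Let a site
consist of a spin and an ancilla, with $\ket0$ maximally entangled, and
take $Q_e=\exp(-\beta h_e/2)$. Then $\psi_E$ is the thermofield double, and
discarding the ancillas leaves the Gibbs state at inverse temperature
$\beta$.

\begin{thm}
\label{thm:weak}
Fix $\Delta$. Suppose that each term meets at most $\Delta$ others, and
that $Q_e^2\ge1-\delta$ with $\delta\le1/(50(\Delta+1))$. Then $\psi_E$ can
be prepared exactly with $O(N)$ expected gates and $O(\log N)$ expected
depth. This includes commuting Gibbs states with
$\beta\le1/(50(\Delta+1))$.
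\end{thm}

\begin{proof}
The operators $Q_e$ and $\sqrt{1-\delta}\,Q_e^{-1}$ are switches of range
$0$ and loss $\delta$, and $M_1\le\Delta+1$. For Gibbs states,
$Q_e^2\ge\exp(-\beta)\ge1-\beta$.
\end{proof}

An earlier perfect sampler for quantum Gibbs states, due to
Fran\c{c}a~\cite{Fr}, uses coupling from the past. Its running time depends
on the degeneracy of the Hamiltonian.

\paragraph{Gapped injective PEPS}
We now allow any fixed $\kappa$. Let $h^S_v$ be the projector onto the
orthogonal complement of $Q_S(\ket0_v\otimes\cH_{V\setminus\{v\}})$. It
acts only on the union of the terms containing $v$. For $X\subseteq V$, the
parent Hamiltonian $H^S_X=\sum_{v\in X}h_v^S$ has kernel
\[
 \cG_X(S)=Q_S\bigl(\ket0_X\otimes\cH_{V\setminus X}\bigr).
\]
Call the state \emph{locally gapped} if the nonzero eigenvalues of $H^S_X$
are at least a constant $\gamma>0$, for all $S\subseteq E$ and all balls
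$X=B_r(e)$.

\begin{thm}
\label{thm:gap}
Suppose that $M_r\le\exp(o(r))$ uniformly in $N$, as on a lattice of any
fixed dimension. Then every locally gapped filtered state, and in
particular every locally gapped injective PEPS, can be prepared exactly
with $O(N)$ expected gates and $O(\log N)$ expected depth.
\end{thm}

\begin{proof}
Fix $S$, a term $e\notin S$ and a large $R$, and put $X=B_{R-1}(e)$. Only
terms meeting $X$ affect $\cG_X(S)$, and they lie in $D_R(e)$. So
$\cG_X(S)=\cG\otimes\cH_{V\setminus B_R(e)}$ for a subspace $\cG$ as in
Lemma~\ref{lem:sub}, and we take $L=Q_e$. For $S'\subseteq S$, let
$\Sigma(S')$ be the spectrum of the compression of $Q_e^2$ to $\cG_X(S')$.
The numbers $a_\pm$ are the extreme points of $\Sigma(S)$. We show that
they are exponentially close.

Let $P$ project onto $\cG_X(S')$, and let $d(e,f)=R$. We first recall the
standard clustering bound~\cite{AAVL}
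\begin{equation}
\label{eq:cl}
 \|PQ_f^2Q_e^2P-PQ_f^2PQ_e^2P\|\le\eta:=\exp(-bR),
\end{equation}
where $b>0$ is a constant. Suppose that each $h^{S'}_v$ overlaps at most
$g$ others. Let $\Gamma$ be the product of the $1-h_v^{S'}$ over $v\in X$,
arranged in $g+1$ layers of factors with disjoint supports. The
detectability lemma~\cite{AAV} states that
$\|\Gamma-P\|\le(1+\gamma/g^2)^{-1/2}$, and we have
$\Gamma^\ell-P=(\Gamma-P)^\ell$. In $PQ_f^2\Gamma^\ell Q_e^2P$, the factors
of $\Gamma^\ell$ outside the light cone of $Q_e^2$ can be moved right and
absorbed in $P$. If $\ell$ is a small enough constant times $R$, the other
factors commute with $Q_f^2$ and can be absorbed in the left $P$. Thus
$PQ_f^2\Gamma^\ell Q_e^2P=PQ_f^2Q_e^2P$, which gives \eqref{eq:cl}.

Let $f_1,\dots,f_n$ be the terms of $S$ that meet both $X$ and its
complement. They are at distance $R$ from $e$, and $n\le M_R$. Let $S_0$ be
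$S$ without these terms, and let $S_j=S_{j-1}+f_j$. The space $\cG_X(S_0)$
is a fixed vector on $X$ tensored with $\cH_{V\setminus X}$. Since
$e\subseteq X$, the set $\Sigma(S_0)$ is a single point.

Now let $\lambda\in\Sigma(S_j)$, write $f=f_j$, and let $P$ project onto
$\cG_X(S_{j-1})$. Since $\cG_X(S_j)=Q_f\,\cG_X(S_{j-1})$, there is a unit
vector $\xi=P\xi$ with
\[
 0=PQ_f(Q_e^2-\lambda)Q_f\,\xi=PQ_f^2(Q_e^2-\lambda)\xi .
\]
By \eqref{eq:cl}, $\|PQ_f^2P\,(PQ_e^2P-\lambda)\xi\|\le\eta$. On the range
of $P$ we have $PQ_f^2P\ge\kappa^{-2}$, so
$\|(PQ_e^2P-\lambda)\xi\|\le\kappa^2\eta$. Hence $\lambda$ is within
$\kappa^2\eta$ of $\Sigma(S_{j-1})$.

It follows that $a_+-a_-\le2M_R\kappa^2\eta$. As $a_+\ge\kappa^{-2}$,
Lemma~\ref{lem:sub} applies with $\delta=2\kappa^4M_R\exp(-bR)$. By the
growth assumption, $50\,\delta M_{4R+3}\le1$ for some constant $R$.
\end{proof}

Ge, Moln\'ar and Cirac~\cite{GMC} assume a gap only for the Hamiltonians of
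the whole system. Our hypothesis also covers balls with open boundary, so
it is stronger than theirs. We use it only to bound $a_-/a_+$. That bound
is a form of local indistinguishability~\cite{CMPS}, and it can sometimes
be proved directly, as in the next example.

\paragraph{The honeycomb AKLT state}
Let $G=(V,E)$ be a finite subgraph of the honeycomb lattice without
isolated vertices, or a bipartite honeycomb torus of girth six. The sites
are the vertices and the terms are the edges. We use the polynomial
representation of~\cite{AAH,KLT}. Let $\cH_v$ be the space of polynomials
of degree at most three in $(x_v,y_v)$, with the $L^2$ norm of the uniform
probability measure on the unit sphere of $\mathbb C^2$. Its homogeneous
part of degree $j$ is a spin $j/2$. Let $\ket0$ be the constant $1$, and
put
\[
 q_{uv}=x_uy_v-y_ux_v,\qquad \psi_S\propto\prod_{e\in S}q_e .
\]
This family splits, and $\psi_E$ is the AKLT state on $G$. It has spin
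$3/2$ at every vertex of degree three, and spin $\deg(v)/2$ at a boundary
vertex $v$.

\begin{thm}
\label{thm:aklt}
The AKLT state on $G$ can be prepared exactly by nearest-neighbor gates and
measurements, with $O(N)$ expected gates and $O(\log N)$ expected depth.
The implied constants are absolute.
\end{thm}

Let $\Omega_v$ be the Bloch vector of $(x_v,y_v)$. It is uniform on the
unit sphere of $\mathbb R^3$, and $|q_{uv}|^2=(1-\Omega_u\cdot\Omega_v)/2$.
Norms are therefore classical partition functions. Let $X\subseteq V$, and
let $J$ be a set of edges that all meet $X$. Fix $\Omega_v=\tau_v$ for
$v\notin X$, where $|\tau_v|\le1$. For $e\in J$ define
\[
 Z_\tau(J)=\int\prod_{uv\in J}(1-\Omega_u\cdot\Omega_v)\prod_{v\in X}d\Omega_v,
 \qquad t_\tau(J,e)=\frac{Z_\tau(J)}{Z_\tau(J-e)} .
\]
The integrand is positive almost everywhere, so $Z_\tau>0$ and
$0<t_\tau\le2$. The choice $\tau=0$ gives free boundary conditions. The
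\emph{depth} of $e$ is the least distance in $G$ from an endpoint of $e$ to
$V\setminus X$.

\begin{lem}
\label{lem:aklt}
There are absolute constants $C$ and $\alpha<1$ such that, for all $X$,
$J$, $\tau$ and all $e\in J$ of depth at least $m\ge1$,
\[
 t_0(J,e)\ge1\qquad\text{and}\qquad|t_\tau(J,e)-t_0(J,e)|\le C\alpha^m .
\]
\end{lem}

\begin{proof}
We use the loop expansion of Kennedy, Lieb and Tasaki~\cite{KLT}. Expand
the product as a sum over subsets of $J$. By the symmetry
$\Omega_v\to-\Omega_v$, a subset contributes only if each vertex of $X$ has
degree $0$ or $2$ in it. Such a subset is a union of \emph{strands} that
share no vertex of $X$. A strand is either a cycle inside $X$, or a path
through $X$ whose two ends, possibly equal, lie outside $X$.

The \emph{size} of a strand is its number of vertices in $X$. Since
$\int(a\cdot\Omega)(\Omega\cdot a')\,d\Omega=a\cdot a'/3$, a path of size
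$k$ has weight at most $3^{-k}$ in absolute value. A cycle has even size
$k\ge6$ and positive weight $3^{1-k}$. Writing $w$ for the weight and
separating the strand through $e$ gives
\begin{equation}
\label{eq:rec}
 t_\tau(J,e)=1+\sum_{\sigma\ni e}w(\sigma)\,
 \frac{Z_\tau(J_\sigma)}{Z_\tau(J-e)} ,
\end{equation}
where $J_\sigma$ is $J$ without the edges at the vertices of $\sigma$ in
$X$.

\emph{The ratio in \eqref{eq:rec}.} Pass from $J-e$ to $J_\sigma$ by
isolating these vertices one at a time, moving away from $e$ along
$\sigma$. For a path, do this on each side of $e$ in turn. For a cycle, go
around in one direction. When $v$ is reached, it has degree at most two in
the current edge set $J'$. Let $e'$ be the next edge of $\sigma$ at $v$. A
vertex of degree at most one integrates to $1$, so isolating $v$ multiplies
$Z_\tau$ by $1/t_\tau(J',e')$. This factor is at most $3/2$, because
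\[
 \int(1-a\cdot\Omega)(1-a'\cdot\Omega)\,d\Omega=1+a\cdot a'/3\ge2/3 .
\]
The last vertex of a cycle has degree at most one and contributes no
factor. So the ratio is a product of $k$ such factors for a path and $k-1$
for a cycle. A strand of size $k$ therefore contributes at most $2^{1-k}$
to \eqref{eq:rec} in absolute value.

\emph{Long strands.} In the honeycomb lattice a directed edge has $32$
non-backtracking continuations of five steps, and two of them close a
hexagon. Hence $O(k\,30^{k/5})$ strands of size $k$ pass through $e$. Put
$\theta=0.99$, which exceeds $30^{1/5}/2$. The strands of size at least $m$
then contribute at most $C_1\theta^m$ in total, for an absolute constant
$C_1$. If $e$ has depth at least $m$, these include all paths through $e$.
Cycles contribute positively, and paths have weight zero when $\tau=0$.
Thus
\begin{equation}
\label{eq:low}
 t_0(J,e)\ge1,\qquad t_\tau(J,e)\ge1-C_1\theta^m .
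\end{equation}

\emph{Short cycles.} Let $\epsilon(m)\le2$ be the supremum of
$|t_\tau-t_0|$ over all instances of depth at least $m$, and let $m$ be
large. On a cycle of size $k\le m$ through $e$, every edge has depth at
least $m-k/2\ge m/2$. By \eqref{eq:low}, each of the $k-1$ factors for this
cycle satisfies
\[
 1/t_0\le1,\qquad 1/t_\tau\le\mu_m:=(1-C_1\theta^{m/2})^{-1},\qquad
 |1/t_\tau-1/t_0|\le\mu_m\,\epsilon(m-k/2).
\]
The products for $\tau$ and for $0$ thus differ by at most
$(k-1)\mu_m^m\,\epsilon(m-k/2)$. At most $2^{k-2}$ cycles of size $k$ pass
through $e$. Subtracting the two versions of \eqref{eq:rec}, we obtain
\[
 \epsilon(m)\le2C_1\theta^m+\mu_m^m
 \sum_{\substack{6\le k\le m\\k\ \mathrm{even}}}c_k\,\epsilon(m-k/2),
 \qquad c_k=(k-1)\,2^{k-2}\,3^{1-k}.
\]
The sum of $c_k$ over all even $k\ge6$ is
\[
 \frac34\sum_{j\ge3}(2j-1)\Bigl(\frac49\Bigr)^j=\frac{176}{225}<\frac45 .
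\]
Choose $\alpha\in(\theta,1)$ so that $\sum_kc_k\alpha^{-k/2}\le4/5$. Choose
$m_0$ so that, for $m\ge m_0$, the recursion holds and $\mu_m^m\le9/8$. Put
$C=\max(20C_1,2\alpha^{-m_0})$. Then $\epsilon(m)\le C\alpha^m$ for
$m\le m_0$. For larger $m$, induction gives
$\epsilon(m)\le(2C_1+\frac9{10}C)\alpha^m\le C\alpha^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aklt}]
Given $S$ and $e\notin S$, put $X=B_{R-1}(e)$, so that $e$ has depth at
least $R$. Let $J\subseteq D_R(e)$ be the set of edges of $S$ that meet
$X$. Let $\cG$ consist of the polynomials $\xi=\chi\prod_{f\in J}q_f$,
where $\chi$ involves only the sites $v\in B_R(e)\setminus X$ and has
degree at most $3-\deg_J(v)$ at each of them.

The edges of $S\setminus J$ avoid $X$, so
$\psi_S\in\cG\otimes\cH_{V\setminus B_R(e)}$. Let $L$ be multiplication by
$q_e$. It maps $\cG$ into $\cH_{B_R(e)}$, since the endpoints of $e$ have
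degree at most two in $J$, and $L\psi_S\propto\psi_{S+e}$. Integrating over
the sites of $X$ first gives
\[
 \|\xi\|^2=2^{-|J|}\int|\chi|^2Z_\tau(J),\qquad
 \|L\xi\|^2=2^{-|J|-1}\int|\chi|^2Z_\tau(J+e),
\]
where $\tau$ lists the Bloch vectors of the remaining variables. Thus
$2\|L\xi\|^2/\|\xi\|^2$ is a weighted average of $t_\tau(J+e,e)$. By
Lemma~\ref{lem:aklt}, it lies within $C\alpha^R$ of a number $t_0\ge1$ that
does not depend on $\xi$.

Lemma~\ref{lem:sub} therefore applies with $\delta=2C\alpha^R$. Since
$M_{4R+3}=O(R^2)$, some absolute constant $R$ satisfies the hypothesis of
Theorem~\ref{thm:main}.
\end{proof}

Insensitivity to the boundary in the honeycomb AKLT model was proved by
cluster expansions in~\cite{KLT,JNY}. We have given a direct proof because
we need the bound uniformly over all sets of edges. As for preparation, the
circuits of Murta, Cruz and Fern\'andez-Rossier~\cite{MCF} succeed with
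exponentially small probability, and the adiabatic scheme of Wei, Malz and
Cirac~\cite{WMC} is approximate and supported by numerical evidence. The
scheme of Guo et al.~\cite{GLWKS} has constant depth, but it yields a state
with random extra sites or random bonds. Theorem~\ref{thm:aklt} produces
the prescribed state on the prescribed graph in every run.

\section{Conclusion}
\label{sec:conc}

Cycles in the lattice do not prevent exact and efficient state preparation.
It is enough that each tensor can be switched on and off locally, with a
failure probability that is small compared with the inverse volume of the
region a failure spoils. This holds for nearly isometric PEPS, for
commuting Gibbs states at high temperature, for locally gapped injective
PEPS on lattices, and for the honeycomb AKLT state. The linear gate count
is optimal, since every entangled site must be acted on.

The results have limits. They assume noiseless gates from a continuous set,
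and we claim none of the robustness of dissipative preparation. The
constants in Theorem~\ref{thm:ex} are modest. Those in
Theorems~\ref{thm:gap} and~\ref{thm:aklt} are very large, because a switch
is synthesized as a general unitary on a ball of radius $R$. We do not know
whether the weaker gap assumption of~\cite{GMC} suffices for exact
preparation. Nor do we settle whether the honeycomb AKLT state can be
prepared in constant depth, as the AKLT chain can.

\end{document}
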